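# On the Uncomputability of the Capacity Region of the Multiple Access Channel with Asymmetric Noisy State Information at the Encoders

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the memoryless state-dependent multiple-access channel (MAC) whose encoders have causal noisy channel state information (CSI) and whose decoder knows the state. Şen, Alajaji, Yüksel and Como found its sum-rate capacity, gave inner and outer bounds, and asked for the whole capacity region. We prove that this region is uncomputable. From a Turing machine and an integer $g$ we construct a channel whose capacity region equals their outer bound if the machine halts, and misses a corner of that bound by at least $g$ bits otherwise. Only one encoder needs CSI. Hence no algorithm approximates the region within any constant, and no single-letter formula with computable cardinality bounds describes it. The same holds with non-causal CSI and for the cooperative MAC. We also determine exactly the CSI distributions for which their inner bound is tight on every channel.

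## I. Introduction and Literature Review

Shannon [2] showed that a single encoder with causal CSI loses nothing by coding over *strategies*, that is, maps from its current observation to an input. For the finite-state MAC (FS-MAC), Jafar [3] proved that strategies achieve the sum-rate capacity when the encoders' observations are independent. Como and Yüksel [4] found the whole region when both observations are deterministic functions of a state known to the decoder. Şen, Alajaji, Yüksel and Como [1] let the observations be conditionally independent noisy versions of that state, and proved that strategies still achieve the sum-rate capacity. They left open the full region, its non-causal extension, and the cooperative MAC with causal noisy CSI at both encoders.

When the channel is driven by states hidden from the decoder, Lapidoth and Steinberg [5], [6] showed that an encoder can help the other user by describing past states. Li, Simeone and Yener [7] enlarged the resulting inner bound. These works leave the capacity region open as well.

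Some other capacities are known to be uncomputable. Elkouss and Pérez-García [8] proved this for channels with memory, and Wydaeghe [9] for Gaussian networks with many nodes. According to [9], Peng has ruled out approximation within one bit for the discrete relay channel and the one-sided interference channel, and a single deterministic interference channel can have a noncomputable sum capacity. We know these last results only through that account and do not use them. We know of no such result for the model of [1], which has one receiver, no feedback and a single-letter sum-rate capacity.

### A. Main Contributions and Connections with the Literature

1. It is undecidable whether the outer bound of [1] is tight or is off by at least $g$ bits (Theorem II.1). This rules out a computable description of the causal and non-causal regions (Corollary II.1). A dichotomy of the same form for the cut-set bound of Gaussian networks appears in [9].
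2. The inner bound of [1] is tight for all channels with a given CSI distribution if and only if that distribution reduces to the deterministic case of [4] (Theorem II.2).
3. The capacity regions of the cooperative FS-MAC and of the strictly causal MAC of [5]–[7] are uncomputable (Corollaries III.1 and III.2).

### B. The Converse Coding Approach

Encoder $b$ observes random tables. The input of encoder $a$ selects one entry of each, and the selected entries act as noise. (An input that selects among noise components already occurs in [6].) To help, encoder $b$ later transmits tables, from which the input of $a$ again selects entries.

If $a$ is to approach the sum-rate capacity, the second selection must reveal the first. We show that this forces the selectors of $a$ to be essentially copies of one another, arranged by permutations of the time axis. The main tool is a Friedgut–Kalai–Naor (FKN) argument [13], [14]. We design the channel so that these permutations must pass a *subgroup test*. Whether this is possible is undecidable, by work of Bowen, Chapman, Lubotzky and Vidick [10], [11] that builds on $\mathrm{MIP}^*=\mathrm{RE}$ [12].

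Section II contains the model and the main results. Section III treats two related models, Section IV gives an example, and Section V concludes. Two lemmas are proved in the appendices.

All alphabets are finite and logarithms are binary. We write $[m]=\{1,\dots,m\}$ and $v_{[n]}=(v_1,\dots,v_n)$. The binary entropy function is $h_2$.

## II. Asymmetric Causal Noisy CSIT and Complete CSIR

The triples $(S_t,S^a_t,S^b_t)$ are i.i.d. with distribution
$$P_S(s)\,P_{S^a|S}(s^a|s)\,P_{S^b|S}(s^b|s).\tag{1}$$
They are independent of the independent uniform messages $W_a,W_b$. The channel is memoryless with law $P_{Y|X^a,X^b,S}$.

**Definition II.1.** In a causal code, $X^i_t$ is a function of $(W_i,S^i_{[t]})$ for $i=a,b$. In a non-causal code it is a function of $(W_i,S^i_{[n]})$. The decoder observes $(Y_{[n]},S_{[n]})$. The closures of the sets of nonnegative rate pairs achievable with vanishing average error probability are denoted by $\mathcal C_{FS}$ and $\mathcal C_{NC}$, respectively.

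Let $T^a,T^b$ be random strategies, independent of each other and of the CSI, and put $X^i=T^i(S^i)$. Let $\mathcal C_{IN}$ be the closed convex hull of the pentagons
$$R_a\le I(T^a;Y|T^b,S),\quad R_b\le I(T^b;Y|T^a,S),\quad R_a+R_b\le I(T^a,T^b;Y|S).$$
Put $C_\Sigma=\max I(T^a,T^b;Y|S)$ and $\mathcal C_{OUT}=\{R_a,R_b\ge0:R_a+R_b\le C_\Sigma\}$. The main result of [1] is that
$$\mathcal C_{IN}\subseteq\mathcal C_{FS}\subseteq\mathcal C_{OUT}\tag{2}$$
and that $C_\Sigma$ is the sum-rate capacity.

**Theorem II.1.** *There is an algorithm that, given a Turing machine $\mathsf M$ and an integer $g\ge1$, outputs an FS-MAC with rational probabilities and constant $S^a$, together with the integer $2^{C_\Sigma}$, such that:*

*(i) if $\mathsf M$ halts, then $\mathcal C_{FS}=\mathcal C_{OUT}$;*

*(ii) otherwise, every pair in $\mathcal C_{NC}$, and hence in $\mathcal C_{FS}$, satisfies $R_a\le C_\Sigma-g$.*

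**Corollary II.1.** *Let $C_a$ be the largest $R_a$ in $\mathcal C_{FS}$, or in $\mathcal C_{NC}$. No algorithm approximates $C_a$ within a fixed constant, and none produces upper bounds converging to $C_a$.*

*Proof.* An estimate with error at most $g/3$ would decide whether $\mathsf M$ halts. So would running $\mathsf M$ while waiting for an upper bound below $C_\Sigma$. ∎

**Remark II.1.** Consider a single-letter formula that uses finitely many auxiliary variables with computable cardinality bounds, and finitely many non-strict linear inequalities in rates and entropies. Subdividing the compact set of distributions gives upper bounds converging to its largest $R_a$. Thus no such formula equals $\mathcal C_{FS}$ or $\mathcal C_{NC}$ for all channels.

For $i=a,b$, let $\bar S^i$ be the posterior vector $P_{S|S^i}(\cdot|S^i)$, and put $h_i=H(\bar S^i|S)$.

**Theorem II.2.** *Fix a distribution (1). For every channel,*
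$$(R_a,R_b)\in\mathcal C_{FS}\ \Longrightarrow\ \big((R_a-h_b)^+,(R_b-h_a)^+\big)\in\mathcal C_{IN}.\tag{3}$$
*Moreover, $\mathcal C_{FS}=\mathcal C_{IN}$ for every channel if and only if $h_a=h_b=0$.*

### A. Subgroup Tests and Copy Systems

We use the following result.

**Theorem II.3 ([10], [11]).** *From $\mathsf M$ one can compute a finite set $\Gamma$, a finite set $\mathcal K$ of words in $\Gamma\cup\Gamma^{-1}$, a nonempty family $\mathcal A$ of subsets of $\mathcal K$, and a rational $\gamma>0$ with the following property. Given permutations $(\rho_s)_{s\in\Gamma}$ of a finite nonempty set $\Omega$, say that $v\in\Omega$ passes if $\{w\in\mathcal K:\rho_wv=v\}\in\mathcal A$.*

*If $\mathsf M$ halts, then for some $(\Omega,\rho)$ all points pass. Otherwise, for every $(\Omega,\rho)$, at least $\gamma|\Omega|$ points fail.*

This is the main theorem of [11], stated as Theorem 7.4 in [10], composed with the reduction from tailored games to subgroup tests in [10]. The quantitative soundness bound of that reduction supplies $\gamma$. We have merged the challenges of the test by requiring a point to pass all those of positive probability. If the resulting family is empty, then $\mathsf M$ does not halt, and we substitute a fixed failing test with $\mathcal A\neq\emptyset$.

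We first recast this problem using equalities only.

**Definition II.2.** A *copy system* consists of the following finite data.

1. A set of *slots*. Each slot has a *type* and is either a *root* or a *copy*. Type $\tau$ has $r_\tau$ roots and $d_\tau r_\tau$ copies, for positive integers $r_\tau,d_\tau$.
2. A set of *rules* $(\alpha;y,y')$. The *anchor* $\alpha$ is the only root of its type, and that type has a single copy $\alpha'$. The slots $y,y'$ share a type different from that of $\alpha$. No two rules involve the same unordered pair of types.
3. A nonempty list $\mathcal E$ of *clauses*. A clause is a set of equations between slots of equal type.

Let $I$ be a set, whose elements we call *tiles*. The *variables* of type $\tau$ are the pairs $(i,u)$, where $i\in I$ and $u$ is a root of type $\tau$. An *assignment* gives each slot $y$ a map $i\mapsto y(i)$ into the variables of its type, with $u(i)=(i,u)$ for roots. Each anchor defines a map $\sigma_\alpha:I\to I$ by $\alpha'(i)=(\sigma_\alpha i,\alpha)$.

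Tile $i$ is *good* if all equations of some clause hold at $i$ and
$$y'(i)=y(\sigma_\alpha i)\quad\text{for every rule }(\alpha;y,y').$$
An assignment on a finite set $I$ is *$\varepsilon$-good* if every $\sigma_\alpha$ is a permutation and at most $\varepsilon|I|$ tiles are not good.

A *causal solution* is an assignment on $\Omega\times\mathbb Z$, with $\Omega$ finite and nonempty, such that:

- every $\sigma_\alpha$ is a permutation and every tile is good;
- each variable of type $\tau$ equals $y(i)$ for exactly $d_\tau$ pairs of a copy $y$ and a tile $i$;
- if $y$ is a copy and $i$ lies in *layer* $h$, meaning $\Omega\times\{h\}$, then $y(i)$ belongs to a tile in layer $h-1$ or $h-2$.

**Lemma II.1.** *From $\mathsf M$ one can compute a copy system and a rational $\varepsilon>0$ such that the system has a causal solution if $\mathsf M$ halts, and has no $\varepsilon$-good assignment on a finite nonempty set otherwise.*

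See Appendix A for the proof.

### B. Tables

Fix a copy system, and choose distinct primes $p_\tau\ge2|\mathcal E|$, one for each type. A *label* $x=(x_y)$ gives each slot of type $\tau$ a value in $[p_\tau]$. Let $\mathcal X$ be the set of labels that satisfy some clause numerically. It contains the all-ones label. Let $\mathcal U_0$ be the set of all value vectors for the roots.

A *table* is an array of bit strings. For integers $q,k\ge1$, entries of *large* tables have $qk$ bits and entries of *small* tables have $k$ bits. Every tile carries two families of tables. A label selects one entry of each table, as follows.

| Family | Large tables | Small tables |
|---|---|---|
| Demand | for each root $u$ of type $\tau$: $d_\tau$ tables indexed by $x_u$ | for each rule: one table indexed by $(x_\alpha,x_y)$ |
| Supply | for each copy $y$: one table indexed by $x_y$ | for each rule: one table indexed by $(x_{\alpha'},x_{y'})$ |

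The two families have equally many tables of each shape. Given labels $x$, demand contents $Z$ and supply contents $B$ for several tiles, let $F(x,Z)$ and $G(x,B)$ list the selected demand and supply entries. Both lists have the same number $\ell_0$ of bits per tile.

**Lemma II.2.** *From the copy system and $\varepsilon$ one can compute $q$ and a rational $\delta>0$ such that the following holds for all $k,N\ge1$. Let $Z$ be uniform demand contents for $N$ tiles, and let $B$ be supply contents depending arbitrarily on $Z$. Let $X\in\mathcal X^N$ be independent of $(Z,B)$, with root values $U$. If*
$$H(U)\ge N(\log|\mathcal U_0|-\delta),\qquad H\big(F(X,Z)\mid G(X,B),X\big)\le\delta kN,\tag{4}$$
*then there is an $\varepsilon$-good assignment on $[N]$.*

See Appendix B for the proof.

### C. Proof of Theorem II.1

**The channel.** Take the system and $\varepsilon$ from Lemma II.1, and $q,\delta$ from Lemma II.2. Choose integers
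$$J\ge(g+2)/\delta,\qquad k\ge1+\delta^{-1}\log|\mathcal X|.$$
One channel use carries $J$ tiles. Let $\mathcal Z$ be the set of their demand contents, and put $\mathcal U=\mathcal U_0^J$ and $\ell=J\ell_0$. Choose an integer $L\ge4\ell|\mathcal Z|$ so large that $\beta_0=2(\ell+g)/L$ satisfies
$$\beta_0\le\tfrac12,\qquad h_2(\beta_0)+\beta_0(2\ell+\log|\mathcal U|)\le1.\tag{5}$$

The state $S$ is a uniformly random function $\mathcal Z\to\{0,1\}$. Encoder $a$ has no CSI. Encoder $b$ observes one random coordinate of the state:
$$S^b=(Z,S(Z)),$$
where $Z$ is uniform on $\mathcal Z$ and independent of $S$. The bit $S(Z)$ will act as a one-time authentication tag for $Z$. The inputs are:

- $X^a=(X,A,P)\in\mathcal X^J\times\{0,1\}^\ell\times\{0,1\}^L$, where $U$ denotes the root values of $X$;
- $X^b=(Z',E,B,V)$, where $Z'\in\mathcal Z$, $E$ is a bit, $B$ is a choice of supply contents, and $V\in\{*\}\cup(\mathcal U\times\{0,1\}^L)$.

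The output $Y=(Y_1,Y_2,Y_3,Y_4)$ is
$$Y_1=A\oplus F(X,Z'),\qquad Y_2=G(X,B),\qquad (Y_3,Y_4)=\begin{cases}(U,P),&V=*,\\ V,&V\ne *,\end{cases}$$
except that $Y_4$ is replaced by independent uniform noise if $E\ne S(Z')$. Put
$$c=\ell+\log|\mathcal U|+L=\log|\mathcal Y|-\ell.$$

**Sum-rate capacity.** Call encoder $b$ *truthful* if $(Z',E)=S^b$ always. For a truthful strategy and any fixed $X^a$, the output $Y_1$ is uniform given $S$.

Any other strategy is untruthful at some value of $S^b$. That value has probability $1/(2|\mathcal Z|)$, and given it, $E\ne S(Z')$ with probability at least $1/2$. The conditional entropy of $Y_4$ is then at least $L/(4|\mathcal Z|)\ge\ell$. Thus $H(Y|T^a,T^b,S)\ge\ell$ in all cases, and $C_\Sigma\le c$.

A truthful encoder $b$ can convey $\ell$ bits through tables with all entries equal, and $\log|\mathcal U|+L$ bits through $V$. So $(0,c)\in\mathcal C_{FS}$, and $C_\Sigma=c$ by (2).

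**Achievability.** Suppose $\mathsf M$ halts, and take a causal solution. Taking disjoint copies, we may assume that $J$ divides $|\Omega|$. Send layers $1,\dots,m$ in order, in $n=m|\Omega|/J$ uses.

Encoder $a$ draws independent uniform values for all variables. It labels slot $y$ of tile $i$ with the value of $y(i)$. These labels lie in $\mathcal X$ because all tiles are good. It draws $A$ and $P$ uniformly and independently.

Match the tables as follows. The large supply table of copy $y$ at tile $i$ is matched to one of the $d_\tau$ large demand tables of the variable $y(i)$, using each demand table once. The small supply table of a rule at $i$ is matched to the small demand table of that rule at $\sigma_\alpha i$. This matching is one-to-one, and matched tables always have the same index selected. Each demand table lies one or two layers before its partner.

Encoder $b$ is truthful and sets $V=*$. It fills each supply table with the contents of its partner, or with zeros if the partner lies before layer 1. This is causal.

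Given the labels, the nonzero part of $G$ consists of distinct entries of $F$, and only layers 1 and 2 contain tables filled with zeros. Hence
$$H(Y_{[n]}|X^a_{[n]},S_{[n]})=n\ell,\qquad H(Y_{[n]}|S_{[n]})\ge nc+(1-2/m)n\ell.$$
Repeating this block gives a memoryless channel from $a$ to the decoder, so $R_a=c-2\ell/m$ is achievable. Letting $m\to\infty$ gives $(c,0)\in\mathcal C_{FS}$. Time sharing with $(0,c)$ and (2) prove (i).

**Converse.** Suppose a pair with $R_a>c-g$ is achievable with non-causal CSI. Take a long code and fix a value of $W_b$ whose error probability is at most the average. From now on, symbols without a time index denote whole sequences. The sequence $X^a$ is independent of $(S,S^b,X^b)$, and Fano's inequality gives
$$I(X^a;Y|S)\ge n(c-g).\tag{6}$$

Call time $t$ *spoiled* if $V_t\ne*$ or $E_t\ne S_t(Z'_t)$. Let $\beta$ be the expected fraction of spoiled times. Given $(S,S^b)$, the output $Y_{4,t}$ at a spoiled time is either known or independent noise. Therefore
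$$I(X^a;Y|S)\le I(X^a;Y|S,S^b)\le n\big(2\ell+\log|\mathcal U|+(1-\beta)L\big),$$
and (6) gives $2\beta\le\beta_0$.

If $Z'_t\ne Z_t$, then $S_t(Z'_t)$ is a fair bit given the entire sequence $S^b$. So the expected fraction of times with $V_t\ne*$ or $Z'_t\ne Z_t$ is at most $2\beta$. At all other times, $Y'=(Y_1,Y_2,Y_3)$ agrees with
$$Y^\circ=(A\oplus F,\;G,\;U),\qquad\text{where } F=F(X,Z),\ G=G(X,B).\tag{7}$$
By Fano's inequality and (5), both $H(Y'|Y^\circ)$ and $H(Y^\circ|Y')$ are at most $n$. Consequently
$$\begin{aligned}
n(c-g)&\le H(Y'|S)+nL-H(Y'|X^a,S)\\
&\le H(Y^\circ|S)-H(Y^\circ|X^a,S)+nL+2n\\
&\le n\ell+H(G|S)+H(U)-H(F,G|X,S)+nL+2n .
\end{aligned}$$
With $N=nJ$, this rearranges to
$$\big[n\log|\mathcal U|-H(U)\big]+\big[H(F,G|X,S)-H(G|S)\big]\le(g+2)n\le\delta N.\tag{8}$$
Both brackets are nonnegative, the second because $H(F|X,S)=n\ell\ge H(G|S)$. The first condition in (4) follows. Also,
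$$H(F|G,X,S)=\big[H(F,G|X,S)-H(G|S)\big]+I(X;G|S)\le\delta N+N\log|\mathcal X|\le\delta kN.$$

Fix a state sequence $s$ with $H(F|G,X,S=s)\le\delta kN$. Given $S=s$, the sequence $Z$ is still uniform, and $X$ keeps its distribution and is independent of $(Z,B)$. Lemma II.2 yields an $\varepsilon$-good assignment, so $\mathsf M$ halts by Lemma II.1. This proves (ii). ∎

### D. Proof of Theorem II.2

The chain $S-\bar S^i-S^i$ is Markov. By (1), each encoder can therefore simulate $S^i$ from $\bar S^i$ and private randomness. That randomness can be fixed without increasing the error probability. Since strategies based on $\bar S^i$ are also strategies based on $S^i$, it suffices to prove (3) when $S^i=\bar S^i$.

Let $T^i_t$ be the strategy that a code induces at time $t$. Let $Q=(t,S_{[t-1]})$, with $t$ uniform on $[n]$. It is shown in [1, Section II] that, given $Q$, the two strategies are independent of each other and of the current CSI, and that
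$$R_a+R_b\le I(T^a,T^b;Y|S,Q)+o(1).$$
Revealing $W_b$ and $S^b_{[n]}$ to the decoder gives
$$\begin{aligned}
R_a-o(1)&\le\tfrac1nI(W_a;Y_{[n]}|W_b,S_{[n]},S^b_{[n]})\\
&\le\tfrac1n\sum_t\big[H(Y_t|T^b_t,S^b_t,S_{[t]})-H(Y_t|T^a_t,T^b_t,S^b_t,S_{[t]})\big]\\
&=I(T^a;Y|T^b,S^b,S,Q)\le I(T^a;Y|T^b,S,Q)+H(S^b|S).
\end{aligned}$$
The bound on $R_b$ is symmetric. The pentagon whose three bounds are conditioned on $Q$ lies in $\mathcal C_{IN}$, because its corners are averages of corners of the pentagons defining $\mathcal C_{IN}$. This proves (3).

If $h_a=h_b=0$, then (2) and (3) give $\mathcal C_{FS}=\mathcal C_{IN}$, which recovers [4]. Section IV proves the other direction. ∎

## III. Cooperative FS-MAC and Strictly Causal States

In the cooperative FS-MAC, both encoders know a common message, and one of them also has a private message.

**Corollary III.1.** *For the cooperative FS-MAC with causal noisy CSI at both encoders and complete CSI at the decoder, no algorithm approximates the largest private rate within a fixed constant.*

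*Proof.* Use the channel of Section II-C, with private message $W_a$ at encoder $a$ and common message $W_b$. The scheme for the halting case is unchanged. So is the converse, which begins by fixing $W_b$. ∎

**Corollary III.2.** *For the MAC of [5]–[7], with independent states known strictly causally to the encoders and unknown to the decoder, no algorithm approximates the largest $R_a$ within a fixed constant. This holds even if only encoder $b$ has a state and the output is a deterministic function of the inputs and that state.*

*Proof.* Take the state $Z$, the inputs $(X,A)$ and $B$, and the output $Y^\circ$ of (7). The scheme for the halting case uses only earlier layers of $Z$, and achieves $R_a=c-L$. If $R_a>c-L-g$ is achievable, Fano's inequality gives (8) directly, with $S$ omitted. Then $\mathsf M$ halts, as before. ∎

## IV. Example: Shannon Strategies under Any Noisy CSI

Fix a distribution (1) with $h_b>0$. The case $h_a>0$ is symmetric. For instance, $S$ may be a fair bit and $S^b$ its image under a binary symmetric channel with crossover probability in $(0,1/2)$. We construct a channel with $\mathcal C_{FS}\ne\mathcal C_{IN}$.

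Identify the $m\ge2$ values of $Z=\bar S^b$ with $\mathbb Z_m$. Let $\pi_z$ be the posterior vector named by $z$, and let $\mathbf 1_s$ be the unit vector at $s$. Define the quadratic score
$$e(s,z)=\tfrac14\big(1+\|\pi_z-\mathbf 1_s\|^2\big)\in[\tfrac14,\tfrac34],\qquad e^*=\mathbb E\,e(S,Z).$$
For every function $Z'$ of $S^b$,
$$\mathbb E\,e(S,Z')=e^*+\tfrac14\mathbb E\|\pi_{Z'}-\pi_Z\|^2.\tag{9}$$

The inputs are $X^a=(A,P)\in\mathbb Z_m\times\{0,1\}$ and $X^b=(Z',B)\in\mathbb Z_m\times[m^3]$. The output has three parts, with conditionally independent erasures:

- $Y_1=A+Z'$;
- $Y_2$ is $B$, erased with probability $1/2$;
- $Y_3$ is $P$, erased with probability $e(S,Z')$.

The rate $R^*=\log m+1-e^*$ is achievable for user $a$. Following the idea of [5], encoder $b$ sets $Z'=Z$ and, in each block, sends the previous block of $Z$ over $Y_2$. This link has capacity $\frac32\log m>\log m$. The decoder can then remove $Z$ from $Y_1$.

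Now fix a strategy $t^b$, and let $\Theta$ be the erasure flag of $Y_3$. Given $S$, the input $X^a$ is independent of $(Z',Y_2,\Theta)$. For every distribution of $T^a$, therefore,
$$I(T^a;Y|T^b=t^b,S)\le\log m+1-\mathbb E\,e(S,Z')-H(Z'|S,Y_2,\Theta).$$
If $Z'\ne Z$ with positive probability, this is below $R^*$ by (9). Otherwise the last entropy is at least $\frac12H(Z|S,\Theta)$. This is positive, since $h_b>0$ and both values of $\Theta$ are possible for every $(s,z)$. There are finitely many strategies $t^b$, so $(R^*,0)\notin\mathcal C_{IN}$. This completes the proof of Theorem II.2.

## V. Conclusion and Remarks

The sum-rate formula of [1] has no computable extension to the whole capacity region, and the inner bound of [1] is tight on all channels only in the deterministic case of [4]. By (3), the inner bound still approximates the region within $h_b$ and $h_a$ bits in the two coordinates.

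Our CSI alphabets grow with the machine. We have not proved uncomputability for each fixed distribution (1) with $h_a+h_b>0$, nor exhibited one channel whose region is noncomputable. Formulas without computable cardinality bounds are not excluded.

## Appendix A: Proof of Lemma II.1

**Construction.** Take the test of Theorem II.3 and discard generators not occurring in $\mathcal K$. Create a *data* type with roots $u_1,u_2$. For each $s\in\Gamma\cup\{0\}$, where $0$ is a new symbol, create a type with one root $\mu_s$ and one copy. Write $\sigma_s$ for $\sigma_{\mu_s}$.

Given a data slot $y$, we can create a data copy $y'$ representing $y\circ\sigma_s^{\pm1}$ as follows. Add a new type with root $\alpha$ and copy $\alpha'$, and add the rule $(\mu_s;\alpha,\alpha')$, which says that $\sigma_\alpha=\sigma_s$. Then add the rule $(\alpha;y,y')$ for the exponent $+1$, or $(\alpha;y',y)$ for the exponent $-1$. Since $\alpha$ is new, no pair of types is repeated.

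For $s\in\Gamma$, put $\pi_s=\sigma_s\sigma_0^{-1}$, so that $\pi_s^{-1}=\sigma_0\sigma_s^{-1}$. Two operations per letter produce a slot $y^w$ representing $y\circ\pi_w$. Create the following data copies:

- $e_1=u_1\circ\sigma_0$ and $e_2=u_2\circ\sigma_0$;
- $e_1^w$ for each $w\in\mathcal K$;
- a new copy $y_{w,j}$, and its transport $y_{w,j}^w$, for each $w\in\mathcal K$ and $j\in[3]$.

If $d$ data copies now exist, including the intermediate ones, add $d$ *filler* copies that occur in no rule or clause. The data type then has $r_\tau=2$ and $d_\tau=d$.

For each $A\in\mathcal A$ and each map $j:\mathcal K\setminus A\to[3]$, include the clause
$$e_1^w=e_1\quad(w\in A),\qquad y_{w,j(w)}=e_1,\quad y^w_{w,j(w)}=e_2\quad(w\notin A).$$

**The non-halting case.** In an $\varepsilon$-good assignment, each identity $y'=y\circ\sigma_s^{\pm1}$ fails on at most $2\varepsilon|I|$ tiles. Permutations preserve cardinality. So outside $O(\varepsilon|I|)$ tiles, with a computable constant, some clause holds at $i$ and all its slots take the values they represent.

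At such a tile, $w\in A$ gives $(\sigma_0\pi_wi,u_1)=(\sigma_0i,u_1)$, so $\pi_wi=i$. For $w\notin A$, the map $y_{w,j(w)}$ takes the value $(\sigma_0i,u_1)$ at $i$ and $(\sigma_0i,u_2)$ at $\pi_wi$, so $\pi_wi\ne i$. Thus $i$ passes the test for $(\pi_s)$. Choose $\varepsilon$ so that the exceptional fraction is below $\gamma$. Then no $\varepsilon$-good assignment exists unless $\mathsf M$ halts.

**The halting case.** Let every point pass for $(\Omega,\rho)$. Put
$$\sigma_0(v,h)=(v,h-1),\qquad\sigma_s(v,h)=(\rho_sv,h-1),$$
so that $\pi_w(v,h)=(\rho_wv,h)$.

For each $w$, color the non-fixed points of $\rho_w$ with three colors so that $v$ and $\rho_wv$ get different colors. Set $y_{w,j}(\rho_wv,h)=e_2(v,h)$ when $v$ has color $j$, and $y_{w,j}=e_1$ at all other tiles. In particular, $y_{w,j}(v,h)=e_1(v,h)$ when $v$ has color $j$. Define the other non-filler copies by the rules. Every tile is then good.

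Each of the $d$ non-filler data copies is injective, commutes with the shift of layers, and points one or two layers down. So each data variable is used at most $d$ times, and the $2|\Omega|$ data variables of a layer are used $d|\Omega|$ times in total. The $d|\Omega|$ filler positions in the next layer bring each count to exactly $d$. Every other variable is used exactly once, from the next layer. This is a causal solution. ∎

## Appendix B: Proof of Lemma II.2

Constants in $O(\cdot)$ can be computed from the copy system and the primes. They do not depend on $q$, $k$ or $N$.

Let $U=(U_v)$ be independent variables, each uniform on $[p_v]$, where $p_v$ is one of our primes. Let $\chi$ be a $[p]$-valued random variable on the same space, where $p=p_v$ for at least one $v$. Write the orthogonal Efron–Stein decomposition [16, Section 8.3] as
$$\Pr(\chi=j|U)=\sum_Tf_{j,T}(U_T),$$
so that $\Pr(\chi=j|U_R)=\sum_{T\subseteq R}f_{j,T}$. Put
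$$\omega_\chi(T)=\sum_j\mathbb Ef_{j,T}^2,\qquad\xi_\chi=\omega_\chi(\emptyset)-\frac1p,\qquad\zeta_\chi=1-\sum_{|T|\le1}\omega_\chi(T).$$
Then $\xi_\chi\ge0$ and $\zeta_\chi\ge\sum_{|T|\ge2}\omega_\chi(T)$. The next lemma is a variant of the FKN theorem [13], [14]. We include a proof.

**Lemma B.1.** *There are $v$ with $p_v=p$ and a permutation $\pi$ of $[p]$ such that $\Pr(\chi\ne\pi(U_v))=O(\sqrt{\xi_\chi+\zeta_\chi})$.*

*Proof.* We may assume that $\eta=\xi_\chi+\zeta_\chi$ is small. Fix $j$, and put $f=1_{\{\chi=j\}}$, $\mu=\mathbb Ef$ and $L_v=\mathbb E[f|U_v]-\mu$. Then
$$|\mu-1/p|\le\sqrt\eta,\qquad\mathbb E\Big(f-\mu-\sum_vL_v\Big)^2\le\eta.$$

Split the indices into two sets, with sums $A$ and $B$ of the $L_v$. Let $(A',B')$ be an independent copy of $(A,B)$. Let $d$ be the total distance to $\{0,1\}$ of the four numbers
$$\mu+A+B,\quad\mu+A'+B,\quad\mu+A+B',\quad\mu+A'+B'.$$
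Then $\|d\|_2\le4\sqrt\eta$, and both $|A-A'|$ and $|B-B'|$ are at most $1+d$.

The smaller of these two differences is at most $2d$. This is clear if $d\ge1$. If $d<1$, the nearest points $n_1,\dots,n_4\in\{0,1\}$ satisfy $n_1+n_4=n_2+n_3$, so $n_1$ equals $n_2$ or $n_3$. By independence,
$$\mathbb E|A-A'|\cdot\mathbb E|B-B'|\le\mathbb E[2d(1+d)]=O(\sqrt\eta).$$
Also $2\operatorname{Var}A\le\mathbb E[|A-A'|(1+d)]\le\mathbb E|A-A'|+O(\sqrt\eta)$, and likewise for $B$. Hence $\operatorname{Var}A\operatorname{Var}B=O(\sqrt\eta)$.

Put $s_v=\operatorname{Var}L_v$ and $s=\sum_v s_v\ge\mu(1-\mu)-\eta$. Averaging over uniformly random splits gives
$$s(s-\max_v s_v)\le\sum_{v\ne v'}s_vs_{v'}=O(\sqrt\eta).$$
Thus $\mathbb E(f-\mathbb E[f|U_v])^2=O(\sqrt\eta)$ for some $v$. Rounding gives an event $E_j$, determined by $U_v$, that differs from $\{\chi=j\}$ with probability $O(\sqrt\eta)$.

The probability of $E_j$ is a multiple of $1/p_v$ close to $1/p$. For small $\eta$, this forces $p_v=p$, and $E_j$ specifies one value of $U_v$. The events for different $j$ are almost disjoint, so they specify different values of the same variable. ∎

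We now prove Lemma II.2. Let $m$ be the largest number of entries in a table. Given $q\geq 2$, choose $r$ with $(1-\frac1{2m})^r\le q^{-2}$, and put $\delta=(rq^2)^{-2}$. We construct an $O(1/q)$-good assignment. It then suffices to take $q$ large.

**Step 1: uniform roots.** For fixed labels $x$, write $F_x=F(x,Z)$, $G_x=G(x,B)$ and
$$\Delta(x)=\frac{H(F_x|G_x)}{kN}.$$
By (4), $\mathbb E\Delta(X)\le\delta$. Changing one tile's label changes $\Delta$ by at most $2\ell_0/(kN)=O(q/N)$.

Marton's inequality [15] states that a distribution on $N$-tuples within relative entropy $N\delta$ of a product distribution can be coupled to it with expected Hamming distance at most $N\sqrt\delta$. Use it to replace $U$ by exactly uniform root values, independently of $(Z,B)$, and leave the copies unchanged. Keep the names $X$ and $U$. Now
$$\mathbb E\Delta(X)=O\Big(\frac1{rq}\Big),\qquad\frac1N\sum_i\Pr(X_i\notin\mathcal X)\le\frac1q.\tag{10}$$

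**Step 2: supply and demand agree equally often.** Give large tables weight $q/N$ and small tables weight $1/N$. Let $kND$ be the total number of bits in $B$ minus $H(B)$.

For labelings $x^1,\dots,x^j$, let $n_F$ and $n_G$ be the weighted numbers of demand and supply entries selected by at least one of them. Then
$$H(F_{x^1},\dots,F_{x^j})=kNn_F,\qquad kN(n_G-D)\le H(G_{x^1},\dots,G_{x^j})\le kNn_G.$$
Since $H(G_x)\le H(F_x)$, we have $H(G_x|F_x)\le H(F_x|G_x)$. So the two displayed entropies differ by at most $kN\sum_l\Delta(x^l)$.

Let $(X,\tilde X)$ be any coupling of $X$ with itself. Let $A_F$ be the weighted sum, over demand tables, of the probabilities that $X$ and $\tilde X$ select the same entry. Define $A_G$ likewise for supply tables. The case $j=2$ gives
$$|A_F-A_G|\le D+O(1/q).\tag{11}$$
Next take $r$ independent samples of $X$. The entropy $H(B)$ is at least that of the selected supply entries, and $B$ and $Z$ have equally many bits. Hence
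$$D\le O(1/q)+\sum_{\text{demand tables}}\text{weight}\cdot\sum_{\text{entries}}\big(1-\Pr(X\text{ selects the entry})\big)^r.\tag{12}$$

**Step 3: copies are close to variables.** For each tile $i$ and copy $y$, choose a variable $y(i)$ of the same type and a permuted version $X^*_{i,y}$ of $U_{y(i)}$ to minimize $\Pr(X_{i,y}\ne X^*_{i,y})$. This defines an assignment. Let $\theta N$ be the sum of these probabilities. On roots, let $X^*=X$. Put $e=\theta+1/q$.

The large demand tables have uniform indices and contribute $O(1/q)$ to (12). Under $X^*$, the index of a small table is uniform, since it involves variables of two different types. Suppose its actual index differs from that one with probability $\theta'$. If $\theta'\le1/(2m)$, its inner sum in (12) is at most $mq^{-2}$. Otherwise that sum is at most $m\le2m^2\theta'$. Thus $D=O(e)$, and (11) gives
$$A_F-A_G=O(e)\quad\text{for every self-coupling of }X.\tag{13}$$

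For a set $R$ of variables, let $X$ and $\tilde X$ be conditionally independent and identically distributed given $U_R$. Put $\psi_R(v)=1$ for $v\in R$, and $\psi_R(v)=1/p_v$ otherwise. The agreement probabilities are:

- $\psi_R(v)$ for a large demand table of the variable $v$;
- $\sum_{T\subseteq R}\omega_\chi(T)$ for a large supply table with index $\chi=X_{i,y}$;
- $\psi_R(v)\psi_R(v')$ for a small table whose slots are assigned $v$ and $v'$, once $X$ is replaced by $X^*$.

The replacement in the small tables changes $A_F-A_G$ by $O(\theta)$.

Take $R=\emptyset$. The small tables cancel, and (13) gives $\frac qN\sum_\chi\xi_\chi=O(e)$.

Next average over a uniformly random $R$. The small tables cancel again. A large demand table has mean agreement probability $\frac12(1+1/p)$. That of a large supply table is at most
$$\omega_\chi(\emptyset)+\tfrac12\sum_{|T|=1}\omega_\chi(T)+\tfrac14\zeta_\chi=\tfrac12(1+1/p)+\tfrac12\xi_\chi-\tfrac14\zeta_\chi.$$
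So (13) gives $\frac qN\sum_\chi\zeta_\chi=O(e)$.

Lemma B.1 and Jensen's inequality now give $\theta^2=O(e/q)=O(\theta/q+1/q^2)$. Therefore
$$e=O(1/q),\qquad\frac qN\sum_\chi\zeta_\chi=O(1/q).\tag{14}$$

**Step 4: the rules hold.** By (14), the contribution of the large tables to $A_G-A_F$ is within $O(1/q)$ of a fixed affine function of the indicator vector of $R$. By (13), the same is true of
$$\Phi(R)=\frac1N\sum_{(\alpha;y,y')}\sum_i\big[\psi_R(\alpha'(i))\psi_R(y'(i))-\psi_R(\alpha(i))\psi_R(y(i))\big].$$

Fix a rule $(\alpha;y,y')$, a set $I_1$ of tiles, and a set $R_2$ of variables of the type of $y$. Put $R_1=I_1\times\{\alpha\}$ and form
$$\Phi(R_1\cup R_2)-\Phi(R_1)-\Phi(R_2)+\Phi(\emptyset).$$
Affine functions cancel. So do all other rules, since none involves both of these types. We obtain, uniformly in $I_1$ and $R_2$,
$$\#\{i:\sigma_\alpha i\in I_1,\ y'(i)\in R_2\}-\#\{i\in I_1:y(i)\in R_2\}=O(N/q).\tag{15}$$

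Let $R_2$ contain all variables of its type, and let $I_1$ be the complement of the range of $\sigma_\alpha$. Then $|I_1|=O(N/q)$. Hence $\sigma_\alpha$ differs from some permutation $\hat\sigma_\alpha$ on $O(N/q)$ tiles, and (15) also holds with $\hat\sigma_\alpha$.

Now choose $R_2$ uniformly at random and put
$$I_1=\{\hat\sigma_\alpha i:\ y'(i)\in R_2,\ y(\hat\sigma_\alpha i)\notin R_2\}.$$
The left side of (15), with $\hat\sigma_\alpha$, equals $|I_1|$. Its mean is $\frac14\#\{i:y'(i)\ne y(\hat\sigma_\alpha i)\}$. So the rule fails on only $O(N/q)$ tiles.

**Step 5: the clauses hold.** Suppose no clause holds at tile $i$. Then every clause equates two slots assigned to distinct variables. Their values under $X^*$ are independent and uniform, so
$$\Pr(X_i^*\in\mathcal X)\le\frac{|\mathcal E|}{\min_\tau p_\tau}\le\frac12.$$
By (10) and (14), the average of $\Pr(X_i^*\notin\mathcal X)$ is $O(1/q)$. So there are $O(N/q)$ such tiles.

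Finally, redefine $\alpha'(i)=(\hat\sigma_\alpha i,\alpha)$ for every anchor. This affects $O(N/q)$ instances of rules and clauses. The resulting assignment is $O(1/q)$-good. ∎
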